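\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper, total={6in, 8.7in}]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}[section]
\allowdisplaybreaks

\title{\textbf{Variational Approximation of the Profile Likelihood for Estimation and Universal Coding}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The profile of a sample records how often its symbols occur and forgets their names. Its likelihood governs universal coding over unknown alphabets and the profile maximum likelihood (PML) approach to property estimation. We prove that a mean-field Evidence Lower Bound approximates the maximal log-likelihood within $O(n^{1/3})$, for every profile of $n$ observations and every alphabet size, and that this order is sharp. We deduce a polynomial-time algorithm for an $\exp(-O(n^{1/3}))$-approximate PML distribution, where the previous guarantee was $\exp(-O(\sqrt n\log n))$. The same decomposition of the likelihood yields a maximal inequality. It shows that the minimax redundancy of patterns is of exact order $n^{1/3}$, in the worst case and in expectation, which closes the gap left by earlier bounds. It also sharpens the competitive analysis of PML. The results extend to $d$ samples with the exponent $d/(d+2)$.
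\end{abstract}

\section{Introduction}

This paper uses variational inference to answer questions about data drawn from a large or unknown alphabet. Many features of such data do not depend on the names of the symbols: entropy and the number of species are examples. The relevant statistic is then the \emph{pattern}, obtained by numbering the symbols in order of appearance, or the \emph{profile}, which is the multiset of their multiplicities. Orlitsky, Santhanam and Zhang \cite{OSZ} showed that patterns can be compressed with vanishing redundancy per symbol, whatever the alphabet. The distribution that maximizes the probability of the observed pattern is the profile maximum likelihood (PML) estimator \cite{OSVZ}. It is sample-optimal for a wide range of symmetric properties \cite{ADOS,HO}. Its likelihood, however, is a permanent, which is hard both to optimize and to analyze.

\vspace{0.2cm}
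The first question is computational: how close to the maximal likelihood can one get in polynomial time? Variational approximations of the permanent were proposed for this purpose by Vontobel \cite{Vontobel}. The first general guarantee, due to Charikar, Shiragur and Sidford \cite{CSS}, was a factor $\exp(-\tilde O(n^{2/3}))$ for $n$ observations. It was improved to $\exp(-O(\sqrt n\log n))$ in \cite{ACSS21}, and in \cite{ACSS20} the term $\sqrt n$ was replaced by the number of distinct multiplicities, which is still of order $\sqrt n$ in the worst case. The statistical theory of PML calls for the exponent $1/3$ \cite{HS}. The corresponding accuracy was reached in \cite{CJSS}, but through a weaker notion of approximation. We obtain the factor $\exp(-O(n^{1/3}))$ against the true maximum, for every profile.

\vspace{0.2cm}
The second question is the order of the minimax redundancy of patterns. The worst-case redundancy was placed between $n^{1/3}$ and $n^{1/2}$ in \cite{OSZ}, and the expected redundancy was studied in \cite{Shamir,Garivier}. Acharya and co-authors \cite{ADO,ADJOS} proved that both lie between a constant times $n^{1/3}$ and $n^{1/3}$ times a power of $\log n$. These are the best bounds known to us. We show that no logarithm is needed. A related question concerns the price of using PML in place of a specialized estimator with failure probability $\delta$. The failure probability of PML is at most $\delta e^{3\sqrt n}$ \cite{ADOS}. Han and Shiragur \cite{HS} improved this to $\delta^{1-c}\exp(c'n^{1/3+c})$ for every $c>0$, and Han \cite{Han} showed that the exponent $1/3$ cannot be lowered. We obtain $\delta\exp(O(n^{1/3}))$ for all $\delta\geq\exp(-n^{2/3})$.

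\vspace{0.2cm}
Our approach resembles the treatment of mixtures by Ch\'erief-Abdellatif and Alquier \cite{CA}. They replace an intractable objective by its mean-field Evidence Lower Bound (ELBO), separate the components through latent labels, and bound the price of the approximation one factor at a time. We adopt their ELBO formulation for the profile likelihood, which is a mixture over permutations. Their bounds hold in expectation, whereas we need bounds that hold for every sample. The new ingredient is a system of latent labels that reproduces the Poisson kernel up to a small \emph{relative} error, and whose histogram essentially takes only $\exp(O(n^{1/3}))$ values.

\vspace{0.2cm}
Several other ingredients come from earlier work. Quantization at the scale of the Poisson standard deviation is the source of the exponent $1/3$ in \cite{ADO,HS}. That variational approximations of the permanent are accurate for matrices of low nonnegative rank is the insight of \cite{ACSS21}, and Lemma~\ref{lem:coef} is a version of it. Han and Niles-Weed \cite{HN} compared permutation mixtures with their i.i.d.\ counterparts in $\chi^2$ divergence. The maximizer of our ELBO is a Kiefer--Wolfowitz estimator \cite{KW}, which was used for distribution estimation in \cite{HNSW}.

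\vspace{0.2cm}
Section~\ref{sec:background} sets up the notation. Section~\ref{sec:elbo} states the bound on the ELBO and derives the algorithm. Section~\ref{sec:max} gives the maximal inequality, applies it to coding and to estimation, and extends the results to several samples. Section~\ref{sec:conclusion} lists remaining questions, and all proofs are collected in Section~\ref{sec:proofs}.

\section{Background and notations}
\label{sec:background}

Let $\Delta_k$ be the set of distributions on $\{1,\dots,k\}$, and $\Delta_\infty$ the set of distributions on the positive integers. We observe $n$ i.i.d.\ letters from $p\in\Delta_k$ and keep only their pattern $\psi$. For instance, \emph{abracadabra} has pattern $12314151231$. The set of patterns of length $n$ is denoted by $\Psi_n$. If $\psi$ has $D$ distinct symbols with multiplicities $m_1,\dots,m_D$, its probability is
\[
P_p(\psi)=\sum_{\sigma}\prod_{j=1}^D p_{\sigma(j)}^{m_j},
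\]
where $\sigma$ ranges over injections from $\{1,\dots,D\}$ into the alphabet. This depends on $\psi$ only through its profile, so patterns and profiles lead to the same likelihood ratios. We put
\[
P^*_k(\psi)=\sup_{p\in\Delta_k}P_p(\psi).
\]
Given a class $\mathcal P\subset\Delta_\infty$, we call $\hat p\in\mathcal P$ a \emph{$\beta$-approximate PML distribution over $\mathcal P$} if $P_{\hat p}(\psi)\geq\beta\sup_{p\in\mathcal P}P_p(\psi)$.

\vspace{0.2cm}
Write $\mathcal K$ for the Kullback--Leibler divergence. The expected and worst-case minimax redundancies are
\[
\bar R_n=\inf_Q\sup_{p\in\Delta_\infty}\mathcal K(P_p,Q),\qquad
\hat R_n=\inf_Q\sup_{p\in\Delta_\infty}\max_{\psi\in\Psi_n}\log\frac{P_p(\psi)}{Q(\psi)},
\]
where $Q$ ranges over distributions on $\Psi_n$. Clearly $\bar R_n\leq\hat R_n$, and Shtarkov's formula \cite{Shtarkov} gives
\begin{equation}
\hat R_n=\log\sum_{\psi\in\Psi_n}P^*_\infty(\psi).
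\label{eq:shtarkov}
\end{equation}

Let $q_\lambda(m)=e^{-\lambda}\lambda^m/m!$ be the Poisson kernel. For finite $k\geq D$, put $m_j=0$ for $D<j\leq k$. For $\lambda=(\lambda_1,\dots,\lambda_k)\in\mathbb R_+^k$, define
\[
A_\lambda(\psi)=\frac1{k!}\sum_{\sigma\in\mathfrak S_k}\prod_{j=1}^kq_{\lambda_{\sigma(j)}}(m_j),
\qquad
\kappa(\psi)=\frac{k!}{(k-D)!}\Big(\frac en\Big)^n\prod_{j=1}^D m_j!.
\]
If $S=\sum_i\lambda_i$ is positive, expanding the Poisson kernels gives
\begin{equation}
\kappa(\psi)A_\lambda(\psi)=\Big(\frac Sn\Big)^ne^{n-S}\,P_{\lambda/S}(\psi)\leq P_{\lambda/S}(\psi).
\label{eq:poisson}
\end{equation}
In particular $P_p(\psi)=\kappa(\psi)A_{np}(\psi)$. If $S=0$, then $A_\lambda(\psi)=0$.

\vspace{0.2cm}
The variational approximation rests on the formula of Donsker and Varadhan, which we only need on a finite set (see \cite{Catoni}, Lemma 1.1.3).

\begin{lemma}
\label{lem:dv}
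Let $G$ be a distribution on a finite set and let $h$ take values in $[-\infty,\infty)$, with $\int e^h dG>0$. Then
\[
\log\int e^h\,dG=\max_\rho\Big\{\int h\,d\rho-\mathcal K(\rho,G)\Big\},
\]
and the maximum is attained at $\rho\propto e^hG$.
\end{lemma}

Let $\Gamma=\{0,1/n,2/n,\dots,n\}$. We give $\lambda$ the prior $G^{\otimes k}$, where $G$ is a distribution on $\Gamma$. The ELBO of a product distribution $\rho=\rho_1\otimes\dots\otimes\rho_k$ is
\[
\mathcal L(\rho,G)=\log\kappa(\psi)+\sum_{j=1}^k\Big\{\int\log q_\lambda(m_j)\,\rho_j(d\lambda)-\mathcal K(\rho_j,G)\Big\}.
\]
By Lemma~\ref{lem:dv},
\begin{equation}
\mathcal L(G):=\max_\rho\mathcal L(\rho,G)=\log\kappa(\psi)+\sum_{j=1}^k\log\int q_\lambda(m_j)\,G(d\lambda).
\label{eq:elbo}
\end{equation}
This function is concave in $G$ and involves no permanent.

\vspace{0.2cm}
Throughout, $C$ and $c$ denote positive absolute constants whose values may change from line to line, and $n$ is assumed to exceed an absolute constant.

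\section{Variational approximation of the profile likelihood}
\label{sec:elbo}

\subsection{A pointwise bound on the ELBO}

Our first result requires no assumption on the pattern or on the size of the alphabet.

\begin{thm}
\label{thm:elbo}
For every $\psi\in\Psi_n$ and every finite $k\geq D$,
\[
0\leq\log P^*_k(\psi)-\max_G\mathcal L(G)\leq Cn^{1/3}.
\]
Moreover, for every large $n$ there are $\psi$ and $k$ for which this difference is at least $cn^{1/3}$.
\end{thm}

Let us explain the exponent. The Poisson kernel has width of order $\sqrt M$ at a multiplicity of order $M$. The range $[M,2M)$ therefore contains about $\sqrt M$ multiplicities that can be told apart, while it holds at most $n/M$ symbols. The two numbers agree at $M=n^{2/3}$, where both equal $n^{1/3}$. Up to logarithms, each dyadic range costs the smaller of the two, and this cost decays geometrically on both sides of $n^{2/3}$.

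\vspace{0.2cm}
Rounding the multiplicities would not achieve this, because the rounding errors add up over all the symbols. Instead we add independent Poisson noise to each multiplicity and restrict the result to a sublattice. The resulting error is exponentially small in the squared ratio of the kernel width to the lattice spacing (Lemma~\ref{lem:lattice}).

\subsection{Application to the computation of PML}

Algorithm~\ref{alg} maximizes $\mathcal L(\rho,G)$ by coordinate ascent. It then obtains a distribution from a single draw of the variational posterior. No further rounding procedure is needed.

\begin{algorithm}[ht]
\caption{Coordinate ascent for approximate PML}
\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input}: multiplicities $m_1,\dots,m_D$ and an alphabet size $k\in\{D,D+1,\dots,\infty\}$
\State replace $k$ by $\min(k,2n^2)$ and set $m_j=0$ for $D<j\leq k$
\State \textbf{Initialize} $G$ as the uniform distribution on $\Gamma$
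\For{$t=1,\dots,\lceil k\log|\Gamma|\rceil$}
\State set $\rho_j(\lambda)\propto q_\lambda(m_j)G(\lambda)$ for $j=1,\dots,k$
\State set $G=\frac1k\sum_{j=1}^k\rho_j$
\EndFor
\State draw $\Lambda_1,\dots,\Lambda_k$ independently, with $\mathbb P(\Lambda_j=\lambda)\propto q_\lambda(m_j)G(\lambda)$
\State \textbf{Output}: $\hat p=(\Lambda_1,\dots,\Lambda_k)/\sum_j\Lambda_j$
\end{algorithmic}
\end{algorithm}

We count real arithmetic operations, evaluations of $\exp$ and $\log$, and draws from explicit finite distributions as unit operations.

\begin{cor}
\label{cor:alg}
For every $\psi\in\Psi_n$ and every $k\in\{D,D+1,\dots,\infty\}$, Algorithm~\ref{alg} uses a number of operations polynomial in $n$. With probability at least $1-\exp(-n^{1/3})$, its output $\hat p\in\Delta_k$ satisfies
\[
P_{\hat p}(\psi)\geq\exp(-Cn^{1/3})\,P^*_k(\psi).
\]
\end{cor}

\section{Universal coding and estimation}
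\label{sec:max}

\subsection{A maximal inequality}

The latent labels behind Theorem~\ref{thm:elbo} also allow us to exchange a sum over patterns with a supremum over distributions.

\begin{thm}
\label{thm:max}
Let $\mathcal P\subset\Delta_\infty$, $E\subset\Psi_n$ and $\delta\in(0,1]$. If $P_p(E)\leq\delta$ for every $p\in\mathcal P$, then
\[
\sum_{\psi\in E}\sup_{p\in\mathcal P}P_p(\psi)\leq\Phi_n(\delta):=\delta\exp\Big(Cn^{1/3}+C\sqrt{\log(1/\delta)}\Big).
\]
\end{thm}

Counting the profiles gives the bound $\delta e^{3\sqrt n}$. Theorem~\ref{thm:max} says that the likelihood behaves as if there were only $\exp(O(n^{1/3}))$ of them. The class $\mathcal P$ is arbitrary, so the supremum may be taken under any constraint.

\subsection{Application to the redundancy of patterns}

We take $E=\Psi_n$ and $\delta=1$ in Theorem~\ref{thm:max}, and use \eqref{eq:shtarkov}. For the lower bound we use the result of \cite{ADO} that $\liminf_n\bar R_n/n^{1/3}>0$.

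\begin{cor}
\label{cor:red}
The minimax redundancies of patterns satisfy
\[
cn^{1/3}\leq\bar R_n\leq\hat R_n\leq Cn^{1/3}.
\]
\end{cor}

In particular, the term $n^{1/3}$ in Theorem~\ref{thm:max} is of optimal order.

\begin{rmk}
The horizon need not be known. The optimal distribution for length $2^j$ has marginals with worst-case redundancy at most $\hat R_{2^j}$ at all shorter lengths. Extend it arbitrarily beyond $2^j$, and mix over $j\geq1$ with weights $1/(j(j+1))$. The resulting sequential code has worst-case redundancy $O(n^{1/3})$ at every length $n$.
\end{rmk}

\subsection{Application to plug-in estimation}

Let $\theta$ map a class $\mathcal P\subset\Delta_\infty$ into a metric space with distance $\ell$. Examples are the entropy, and the sorted vector of probabilities with the $\ell_1$ distance.

\begin{cor}
\label{cor:plug}
Suppose that some estimator $T$, defined on $\Psi_n$, satisfies
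\[
\sup_{p\in\mathcal P}P_p\big(\ell(T,\theta(p))>\varepsilon\big)\leq\delta .
\]
Then, for every $p\in\mathcal P$ and $\beta\in(0,1]$, with probability at least $1-\delta-\Phi_n(\delta)/\beta$, every $\beta$-approximate PML distribution $\hat p$ over $\mathcal P$ satisfies
\[
\ell(\theta(\hat p),\theta(p))\leq2\varepsilon .
\]
\end{cor}

For $\mathcal P=\Delta_k$, Corollaries~\ref{cor:alg} and~\ref{cor:plug} can be combined. Algorithm~\ref{alg} does not depend on $\theta$. Yet it attains, up to a factor $2$, any accuracy that some function of the pattern attains with failure probability $\exp(-Cn^{1/3})$, for $C$ large enough.

\subsection{Extension to several samples}
\label{sec:several}

Comparing distributions requires $d\geq2$ independent samples, each of size $n$, from distributions $p^1,\dots,p^d$ on a common alphabet. Now $p=(p^1,\dots,p^d)$, the set $\Delta_k$ consists of such $d$-tuples, and $\psi$ is the pattern of the concatenated samples. Each multiplicity $m_j$ and each intensity $\lambda_i$ becomes a vector with $d$ coordinates, and
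\[
q_\lambda(m)=\prod_{a=1}^dq_{\lambda^a}(m^a),\qquad
\kappa(\psi)=\frac{k!}{(k-D)!}\Big(\frac en\Big)^{dn}\prod_{j,a}m_j^a!,\qquad
\Gamma=\{0,1/n,\dots,n\}^d.
\]
Identity \eqref{eq:poisson} holds with one factor $(S^a/n)^ne^{n-S^a}$ for each sample, where $S^a=\sum_i\lambda_i^a$ and each coordinate is normalized by its own sum. In Algorithm~\ref{alg} we replace $2n^2$ by $2dn^2$ and normalize in the same way.

\begin{thm}
\label{thm:several}
Fix $d$, let $r_n=n^{d/(d+2)}$, and allow all constants to depend on $d$.
\begin{itemize}
\item Theorem~\ref{thm:elbo} and Corollary~\ref{cor:alg} hold with $r_n$ in place of $n^{1/3}$.
\item Theorem~\ref{thm:max} and Corollary~\ref{cor:plug} hold with $\Phi_n(\delta)=\delta^{1-\eta_n}e^{Cr_n}$, where $\eta_n=Cn^{-1/(2d+4)}\log n$.
\item The worst-case redundancy satisfies $cr_n\leq\hat R_n\leq Cr_n$.
\end{itemize}
\end{thm}

The polynomial-time guarantee of \cite{CSS} has the exponent $2d/(2d+1)$. For two samples, Theorem~\ref{thm:several} lowers it from $4/5$ to $1/2$.

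\section{Conclusion}
\label{sec:conclusion}

A mean-field ELBO captures the maximal profile log-likelihood up to $O(n^{1/3})$, and this is also the exact order of the redundancy of patterns. We have not tried to optimize the constants. In particular, we do not prove that $\hat R_n/n^{1/3}$ or $\bar R_n/n^{1/3}$ converges.

The lower bound in Theorem~\ref{thm:elbo} concerns the value of this relaxation. It is not a hardness result, and another polynomial-time method might approximate PML more closely. Finally, the code behind Corollary~\ref{cor:red} is Shtarkov's, and we give no efficient implementation of it.

\section{Proofs}
\label{sec:proofs}

We work with $d\geq1$ samples from the start, in the notation of Subsection~\ref{sec:several}. Constants depend only on $d$, and $n$ exceeds such a constant. Put
\[
r=n^{d/(d+2)},\qquad M_*=n/r,\qquad g_M=3+2\max\{0,\log(M_*/M)\}\quad(M\geq1),
\]
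so that $r=M_*^{d/2}$. Let $M_0$ be the smallest power of two that is at least $M_*^{1/4}=n^{1/(2d+4)}$. For large $n$ we have $M_0\geq8$ and $M_0\geq g_M$ for all $M\geq1$.

For an integer $l\geq1$, let $\langle l\rangle$ be the largest power of two not exceeding $l$. The \emph{scale} of a nonzero vector $m$ is $\langle\max_am^a\rangle$. A pattern has at most $dn$ symbols, and at most $dn/M$ of them have scale $M$.

Finally, put $\gamma(l)=l!\,e^l/l^l=1/q_l(l)$, with $\gamma(0)=1$. This sequence is increasing. It satisfies $\gamma(l)\leq e^l$, and Stirling's bound gives $\gamma(l)\leq e\sqrt l\leq(1+l)^2$ for $l\geq1$.

\subsection{Some useful lemmas}

\subsubsection{Estimates on the Poisson kernel}

Call a scalar pair $(l,x)$ \emph{deviant} if $l\geq M_0$ and $x\notin[\langle l\rangle/8,\,8\langle l\rangle]$. For vectors $m$ and $\lambda$, let $w(m,\lambda)$ be the largest $m^a$ such that $(m^a,\lambda^a)$ is deviant, and $0$ if there is no such $a$. Given $p\in\Delta_k$, let $N_i$ be the vector of counts of letter $i$, and put
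\[
W=\sum_{i=1}^kw(N_i,np_i)\in\{0,\dots,dn\}.
\]

\begin{lemma}
\label{lem:deviant}
If $(l,x)$ is deviant, then $q_x(l)\leq xe^{-l}$. Moreover, for every $p\in\Delta_k$ and $K\geq0$,
\[
P_p(W\geq K)\leq e\,\gamma(n)^de^{-K/2}.
\]
\end{lemma}

\begin{proof}
We use $q_x(l)\leq(ex/l)^le^{-x}$. For a deviant pair, either $x<l/8$ or $x>4l$. In the first case, since $e/8<e^{-1}$ and $l\geq8$,
\[
q_x(l)\leq x\,\frac el\Big(\frac e8\Big)^{l-1}\leq x\,\frac{e^2}{l}\,e^{-l}\leq xe^{-l}.
\]
In the second case, $q_x(l)\leq e^{-l(3-\log4)}\leq xe^{-l}$.

Now let the $N_i^a$ be independent Poisson variables with means $np_i^a$. By the first claim,
\[
\mathbb E\,e^{W/2}\leq\prod_{i=1}^k\Big(1+\sum_{a=1}^d\sum_{l\geq M_0}np_i^a\,e^{-l/2}\Big)\leq\exp\big(3dn\,e^{-M_0/2}\big)\leq e.
\]
The law of the counts under $P_p$ is obtained by conditioning on $\sum_iN_i^a=n$ for all $a$, an event of probability $\gamma(n)^{-d}$. Markov's inequality concludes the proof.
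\end{proof}

The next lemma separates the variables $l$ and $x$ using few nonnegative terms.

\begin{lemma}
\label{lem:lattice}
Let $H\geq g\geq3$ and $s=\lfloor\sqrt{H/g}\rfloor$. For every integer $l\in[H,2H)$ and every $x\in[H/8,8H]$,
\[
\sum_{z\in s\mathbb N,\ z\leq40H}s\binom zl\cdot\frac{e^{-2x}x^z}{z!}=(1+\eta)\,q_x(l)\qquad\text{with }|\eta|\leq4e^{-g}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be Poisson with mean $x$. Since $\binom zl e^{-2x}x^z/z!=q_x(l)q_x(z-l)$ for $z\geq l$, the left-hand side equals
\[
q_x(l)\cdot s\,\mathbb P(l+Y\in s\mathbb Z,\ l+Y\leq40H).
\]
Fourier inversion gives $s\,\mathbb P(l+Y\in s\mathbb Z)=\sum_{y\bmod s}\mathbb E\,e^{2\pi\mathrm iy(l+Y)/s}$. The term $y=0$ equals $1$. For $0<|y|\leq s/2$, the corresponding term has modulus
\[
\exp\big(-2x\sin^2(\pi y/s)\big)\leq\exp(-8xy^2/s^2)\leq e^{-gy^2}.
\]
These moduli add up to at most $3e^{-g}$. The truncation removes at most
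\[
s\,\mathbb P(Y>38H)\leq s\,e^{-38H+(e-1)x}\leq s\,e^{-24H}\leq e^{-g}.\qedhere
\]
\end{proof}

For $\lambda\in[0,n]^d$, define a random $\lambda'\in\Gamma$ by rounding each coordinate independently to an adjacent multiple of $1/n$, in such a way that $\mathbb E\lambda'=\lambda$.

\begin{lemma}
\label{lem:round}
We have $\mathbb E\,q_{\lambda'}(0)\geq q_\lambda(0)$, and $\mathbb E\,q_{\lambda'}(m)\geq e^{-d/n}q_\lambda(m)$ for every $m$.
\end{lemma}

\begin{proof}
The first claim is Jensen's inequality. For the second, use $e^{-\lambda'^a}\geq e^{-\lambda^a-1/n}$ and $\mathbb E(\lambda'^a)^{m^a}\geq(\lambda^a)^{m^a}$ in each coordinate.
\end{proof}

\subsubsection{A decomposition of the likelihood}

We define a finite set of labels $\zeta$, together with nonnegative functions $U(m,\zeta)$ and $V(\zeta,\lambda)$ for $m\in\{0,\dots,n\}^d$ and $\lambda\in\mathbb R_+^d$. There are three kinds of labels.

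\begin{itemize}
\item The \emph{null label} $0$ has $U(m,0)=\mathbf 1\{m=0\}$ and $V(0,\lambda)=q_\lambda(0)$.

\item A \emph{deviant label} is a pair $\zeta=(m',w')$, where $m'\in\{0,\dots,n\}^d$ and $w'\geq M_0$ is the value of a coordinate of $m'$. We call $w'$ its \emph{weight}, and put
\[
U(m,\zeta)=\mathbf 1\{m=m'\},\qquad V(\zeta,\lambda)=q_\lambda(m')\,\mathbf 1\{w(m',\lambda)=w'\}.
\]

\item A \emph{regular label} is a tuple $\zeta=(M;\zeta^1,\dots,\zeta^d)$, where the scale $M\leq n$ is a power of two. Each $\zeta^a$ is either an integer $l\in[0,M_0)$ or a pair $(H,z)$. In a pair, $H\in[M_0,M]$ is a power of two and $z\in[0,40H]$ is a multiple of $s=\lfloor\sqrt{H/g_M}\rfloor$. We put
\[
U(m,\zeta)=\mathbf 1\{m\neq0\text{ has scale }M\}\prod_au(m^a,\zeta^a),\qquad V(\zeta,\lambda)=\prod_av(\zeta^a,\lambda^a),
\]
where
\begin{align*}
u(l',l)&=\mathbf 1\{l'=l\},& v(l,x)&=q_x(l),\\
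u(l',(H,z))&=\mathbf 1\{H\leq l'<2H\}\,s\binom z{l'},& v((H,z),x)&=\mathbf 1\{H/8\leq x\leq8H\}\frac{e^{-2x}x^z}{z!}.
\end{align*}
\end{itemize}

Consider $\tilde q_\lambda(m)=\sum_\zeta U(m,\zeta)V(\zeta,\lambda)$. If $m=0$, only the null label contributes. If $w(m,\lambda)>0$, only the deviant label $(m,w(m,\lambda))$ contributes. In both cases $\tilde q_\lambda(m)=q_\lambda(m)$. Otherwise, only the regular labels with the same scale as $m$ contribute. Their sum factorizes over the coordinates, and Lemma~\ref{lem:lattice} applies to each coordinate with $m^a\geq M_0$. Hence, in all cases,
\begin{equation}
e^{-\epsilon(m)}q_\lambda(m)\leq\tilde q_\lambda(m)\leq e^{\epsilon(m)}q_\lambda(m),
\label{eq:kernel}
\end{equation}
where $\epsilon(0)=0$ and $\epsilon(m)=8d\,e^{-g_M}$ for $m$ of scale $M$. Writing $t=M/M_*$, we have $dn/M=dr/t$ and $e^{-g_M}\leq\min(1,t^2)$. So for every pattern,
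\begin{equation}
\sum_{j}\epsilon(m_j)\leq8d^2r\sum_{M}\min(t,1/t)\leq Cr,
\label{eq:error}
\end{equation}
because $t$ runs through a geometric progression of ratio $2$.

\vspace{0.2cm}
Fix a finite $k$. The \emph{type} of a sequence of labels $(\zeta_1,\dots,\zeta_k)$ is its histogram $\nu=(\nu_\zeta)$. A type is determined by its \emph{regular part} and its \emph{deviant part}, that is, by its restrictions to these two kinds of labels. Let $K(\nu)$ be the total weight of its deviant labels, counted with multiplicity. Call a type, or its regular part, \emph{admissible} if it contains at most $dn/M$ regular labels of scale $M$, for every $M$. Define
\[
a_\nu(\psi)=\sum_{(\zeta_1,\dots,\zeta_k)\text{ of type }\nu}\ \prod_{j=1}^kU(m_j,\zeta_j),
\qquad
b_\nu(\lambda)=\frac1{k!}\sum_{\sigma\in\mathfrak S_k}\prod_{j=1}^kV(\zeta_j,\lambda_{\sigma(j)}).
\]
In $b_\nu$, any sequence of type $\nu$ may be used, as the value does not depend on the choice. Note that $a_\nu(\psi)=0$ unless $\nu$ is admissible and $K(\nu)\leq dn$.

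\begin{lemma}
\label{lem:decomp}
For every $p\in\Delta_k$, every pattern $\psi$ with $D\leq k$ and every $K$,
\[
e^{-Cr}P_p(\psi,\,W=K)\leq\kappa(\psi)\sum_{\nu:\,K(\nu)=K}a_\nu(\psi)\,b_\nu(np)\leq e^{Cr}P_p(\psi,\,W=K).
\]
\end{lemma}

\begin{proof}
Let $\lambda=np$. In the computation leading to \eqref{eq:poisson}, the permutation $\sigma$ specifies which letter each symbol of the pattern stands for. Therefore
\[
P_p(\psi,\,W=K)=\frac{\kappa(\psi)}{k!}\sum_\sigma\mathbf 1\Big\{\sum_jw(m_j,\lambda_{\sigma(j)})=K\Big\}\prod_jq_{\lambda_{\sigma(j)}}(m_j).
\]
By \eqref{eq:kernel} and \eqref{eq:error}, replacing $q$ by $\tilde q$ multiplies each term by a factor in $[e^{-Cr},e^{Cr}]$. Expand each $\tilde q$ as a sum over labels. In every nonzero term, the total weight of the deviant labels equals $\sum_jw(m_j,\lambda_{\sigma(j)})$. Grouping the label sequences by type gives the middle expression of the lemma.
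\end{proof}

\begin{lemma}
\label{lem:count}
There are at most $e^{Cr}$ admissible regular parts. The number $T_K$ of deviant parts of total weight $K$ satisfies
\[
T_K\leq\exp\big(K(d+1)\log(n+1)/M_0\big).
\]
If $d=1$, then also $T_K\leq e^{3\sqrt K}$.
\end{lemma}

\begin{proof}
Fix a scale $M$ and put $t=M/M_*$. Since $s\geq\frac12\sqrt{H/g_M}$, each coordinate of a regular label of scale $M$ takes at most $M_0+C\sqrt{Mg_M}$ values. As $M_0^d\leq Cr^{1/2}$, the number of these labels is at most
\[
N=\big\lceil Cr^{1/2}+Cr(tg_M)^{d/2}\big\rceil.
\]
An admissible part uses at most $Q=dr/t$ of them, counted with multiplicity. This leaves at most $\binom{N+\lfloor Q\rfloor}{N}$ possibilities. The logarithm of this number is at most $\min\{\varphi(N,Q),\varphi(Q,N)\}$, where
\[
\varphi(x,y)=x\log\big(e(1+y/x)\big)
\]
is increasing in both arguments and subadditive in the first. Thus
\begin{align*}
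\varphi(N,Q)&\leq Cr^{1/2}\log n+Cr\,t^{d/2}\big(1+\log(1/t)\big)^{1+d/2}&&\text{if }t\leq1,\\
\varphi(Q,N)&\leq Cr\,t^{-1}(1+\log t)&&\text{if }t>1.
\end{align*}
There are $O(\log n)$ scales, and $t$ runs through a geometric progression. These bounds therefore add up to at most $Cr^{1/2}\log^2n+Cr\leq Cr$.

A deviant part of total weight $K$ consists of at most $K/M_0$ labels, chosen among at most $d(n+1)^d$. This gives the first bound on $T_K$. If $d=1$, a deviant label is determined by its weight. Then $T_K$ is at most the number of partitions of the integer $K$, which is at most $e^{\pi\sqrt{2K/3}}$.
\end{proof}

The last lemma gives the price of the mean-field approximation for a single type, as a product of one factor per label.

\begin{lemma}
\label{lem:coef}
Let $\bar v_\zeta=\frac1k\sum_{i=1}^kV(\zeta,\lambda_i)$. For every type $\nu$,
\[
b_\nu(\lambda)\leq\prod_{\zeta\neq0}\gamma(\nu_\zeta)\ \prod_\zeta\bar v_\zeta^{\,\nu_\zeta}.
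\]
\end{lemma}

\begin{proof}
We may assume that $\bar v_\zeta>0$ whenever $\nu_\zeta>0$, as otherwise $b_\nu(\lambda)=0$. The number $k!\,b_\nu(\lambda)/\prod_\zeta\nu_\zeta!$ is the coefficient of $\prod_\zeta x_\zeta^{\nu_\zeta}$ in the polynomial
\[
F(x)=\prod_{i=1}^k\sum_\zeta V(\zeta,\lambda_i)\,x_\zeta,
\]
whose coefficients are nonnegative. Take $x_\zeta=\nu_\zeta/\bar v_\zeta$ if $\nu_\zeta>0$, and $x_\zeta=0$ otherwise. The inequality between arithmetic and geometric means gives $F(x)\leq(\sum_\zeta\bar v_\zeta x_\zeta)^k=k^k$. Since $\sum_\zeta\nu_\zeta=k$, it follows that
\[
b_\nu(\lambda)\leq\frac{k^k}{k!}\prod_\zeta\frac{\nu_\zeta!}{\nu_\zeta^{\nu_\zeta}}\,\bar v_\zeta^{\,\nu_\zeta}
=\frac{\prod_\zeta\gamma(\nu_\zeta)}{\gamma(k)}\prod_\zeta\bar v_\zeta^{\,\nu_\zeta}.
\]
Finally, $\gamma(\nu_0)\leq\gamma(k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:elbo}}

\begin{proof}
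\emph{The ELBO is a lower bound.} By \eqref{eq:elbo} and independence,
\begin{equation}
e^{\mathcal L(G)}=\mathbb E_{\Lambda\sim G^{\otimes k}}\big[\kappa(\psi)A_\Lambda(\psi)\big].
\label{eq:evidence}
\end{equation}
By \eqref{eq:poisson}, this is at most $P^*_k(\psi)$.

\vspace{0.2cm}
\emph{The gap is at most $Cr$.} Fix $p\in\Delta_k$ and put $\lambda=np$. Let $\nu$ be an admissible type. Every vector of nonnegative integers lying coordinatewise below its regular part is again an admissible regular part. By Lemma~\ref{lem:count},
\[
\prod_{\zeta\text{ regular}}\gamma(\nu_\zeta)\leq\prod_{\zeta\text{ regular}}(1+\nu_\zeta)^2\leq e^{Cr}.
\]
For deviant labels we use $\gamma(\nu_\zeta)\leq e^{\nu_\zeta}$. Put $\chi_\zeta=e$ for deviant labels and $\chi_\zeta=1$ for the others. Lemmas~\ref{lem:decomp} and~\ref{lem:coef} give
\begin{align*}
P_p(\psi)&\leq e^{Cr}\kappa(\psi)\sum_\nu a_\nu(\psi)\prod_\zeta(\chi_\zeta\bar v_\zeta)^{\nu_\zeta}
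=e^{Cr}\kappa(\psi)\prod_{j=1}^k\sum_\zeta U(m_j,\zeta)\chi_\zeta\bar v_\zeta\\
&\leq e^{Cr}\kappa(\psi)\prod_{j=1}^k\frac1k\sum_{i=1}^kq_{\lambda_i}(m_j)\Big(1+e\,\mathbf 1\{w(m_j,\lambda_i)>0\}\Big),
\end{align*}
where the last step uses \eqref{eq:kernel} and \eqref{eq:error}.

It remains to absorb the deviant terms into the prior. Let $\lambda_i[a,l]$ be the vector $\lambda_i$ with its coordinate $a$ replaced by $l$. If $(m^a,\lambda_i^a)$ is deviant and $l=m^a$, Lemma~\ref{lem:deviant} gives
\[
q_{\lambda_i}(m)\leq\lambda_i^ae^{-l}\gamma(l)\,q_{\lambda_i[a,l]}(m).
\]
The $j$-th factor of the last product is therefore at most $\int q_\xi(m_j)\,G_1(d\xi)$, where
\[
G_1=\frac1k\sum_{i=1}^k\Big(\delta_{\lambda_i}+e\sum_{a=1}^d\sum_{l=M_0}^n\lambda_i^ae^{-l}\gamma(l)\,\delta_{\lambda_i[a,l]}\Big)
\]
and $\delta_\xi$ is the unit mass at $\xi$. This measure is carried by $[0,n]^d$. Since $\sum_{i,a}\lambda_i^a=dn$ and $M_0$ grows like a power of $n$, its mass is at most $1+1/k$. Normalizing it divides the product over $j$ by at most $(1+1/k)^k\leq e$. Rounding it to $\Gamma$ as in Lemma~\ref{lem:round} costs at most a further factor $e^{dD/n}\leq e^{d^2}$. We obtain a distribution $G$ on $\Gamma$ with $P_p(\psi)\leq e^{Cr+\mathcal L(G)}$, as required.

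\vspace{0.2cm}
\emph{The order is sharp.} Choose an integer $h\geq4$, depending only on $d$, such that
\[
\sup_{y\in\mathbb R}\sum_{t\in\mathbb Z}e^{-(ht-y)^2}\leq(3/2)^{1/d}.
\]
Let $J$ be the largest integer with $J^dh^2(J+1)^2\leq n/2$, so that $J^d\geq cr$. Take one symbol of multiplicity $(h^2t_1^2,\dots,h^2t_d^2)$ for each $t\in\{1,\dots,J\}^d$, and give all remaining observations to one last symbol. Put $k=D=J^d+1$ and $B=\prod_jq_{m_j}(m_j)$.

The inequality $\log y\leq y-1$ gives $q_x(l)\leq q_l(l)\,e^{-(\sqrt l-\sqrt x)^2}$. Hence $\sum_jq_\lambda(m_j)/q_{m_j}(m_j)\leq5/2$ for every $\lambda$. By the inequality between arithmetic and geometric means, every $G$ satisfies
\[
e^{\mathcal L(G)}\leq\kappa(\psi)B\Big(\frac5{2k}\Big)^k.
\]
On the other hand, taking $np_j=m_j$ and keeping only the identity permutation gives $P^*_k(\psi)\geq\kappa(\psi)B/k!$. The gap is thus at least $k\log(2e/5)-\log\gamma(k)\geq cr$.
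\end{proof}

\subsection{Proof of Corollary~\ref{cor:alg}}

\begin{proof}
\emph{Reduction of the alphabet.} Let $p$ have finite support. Round the vectors $\lambda_i=np_i$ independently as in Lemma~\ref{lem:round}. Then
\[
\mathbb E\big[\kappa(\psi)A_{\lambda'}(\psi)\big]\geq e^{-d^2}P_p(\psi).
\]
If all the sums $\sum_i\lambda_i'^a$ are at most $2n$, then at most $2dn^2$ of the $\lambda'_i$ are nonzero, and \eqref{eq:poisson} bounds the quantity in brackets by $P^*_{2dn^2}(\psi)$. Otherwise \eqref{eq:poisson} bounds it by $(2/e)^nP^*_\infty(\psi)$. Finitely supported distributions are dense in total variation, and $P_p(\psi)$ is continuous in $p$. Taking the supremum over $p$, we get for large $n$
\[
P^*_{2dn^2}(\psi)\geq\tfrac12e^{-d^2}P^*_\infty(\psi).
\]
We may thus assume $k\leq2dn^2$. Since $|\Gamma|=(n^2+1)^d$, the number of operations is polynomial in $n$.

\vspace{0.2cm}
\emph{Coordinate ascent.} This step is classical \cite{CT}, and we recall the argument. Let $G_0,G_1,\dots$ be the iterates. Line 5 maximizes $\mathcal L(\rho,G)$ in $\rho$, by Lemma~\ref{lem:dv}. Line 6 gives the unique maximizer in $G$. So $\mathcal L(G_t)$ is nondecreasing, and any maximizer $G^*$ of $\mathcal L$ is a fixed point of the iteration.

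Put $f_j(G)=\int q_\lambda(m_j)\,G(d\lambda)$. For $\lambda$ in the support of $G^*$, the fixed-point equation says that the weights $\omega_j(\lambda)=q_\lambda(m_j)/(kf_j(G^*))$ add up to $1$ over $j$. Furthermore,
\[
\frac{G_{t+1}(\lambda)}{G_t(\lambda)}=\sum_{j=1}^k\omega_j(\lambda)\frac{f_j(G^*)}{f_j(G_t)}.
\]
Take logarithms, apply Jensen's inequality and integrate against $G^*$. Since $\int\omega_j\,dG^*=1/k$,
\[
\mathcal K(G^*,G_t)-\mathcal K(G^*,G_{t+1})\geq\frac{\mathcal L(G^*)-\mathcal L(G_t)}k.
\]
We sum over $t$ and use $\mathcal K(G^*,G_0)\leq\log|\Gamma|$. The final iterate $G$ then satisfies $\mathcal L(G)\geq\mathcal L(G^*)-1$.

\vspace{0.2cm}
\emph{The posterior draw.} The vector $\Lambda$ drawn in line 8 has density $\kappa(\psi)e^{-\mathcal L(G)}\prod_jq_{\Lambda_j}(m_j)$ with respect to $G^{\otimes k}$. Consider the event
\[
\mathcal B=\big\{\kappa(\psi)A_\Lambda(\psi)<e^{\mathcal L(G)-r}\big\}.
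\]
Both $\mathcal B$ and $G^{\otimes k}$ are invariant under permutations of the coordinates. We may therefore average the density over permutations, which gives
\[
\mathbb P(\mathcal B)=e^{-\mathcal L(G)}\,\mathbb E_{\Lambda\sim G^{\otimes k}}\big[\kappa(\psi)A_\Lambda(\psi)\mathbf 1_{\mathcal B}\big]\leq e^{-r}.
\]
The normalizing sums are positive, since $m_j^a>0$ forces $\Lambda_j^a>0$. Outside $\mathcal B$, inequality \eqref{eq:poisson} and Theorem~\ref{thm:elbo} give
\[
P_{\hat p}(\psi)\geq\kappa(\psi)A_\Lambda(\psi)\geq e^{\mathcal L(G^*)-1-r}\geq e^{-Cr}P^*_k(\psi).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:max}}

\begin{proof}
There are finitely many patterns, so the left-hand side is approached along finite subclasses of $\mathcal P$. Each member of such a subclass can be approximated in total variation by finitely supported distributions, and the claimed bound is continuous in $\delta$. It is therefore enough to treat $\mathcal P\subset\Delta_k$ for a finite $k\geq dn$, with constants independent of $k$.

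In the sums below, $\nu$ ranges over admissible types with $K(\nu)\leq dn$. We use the lower bound of Lemma~\ref{lem:decomp} in the first line and its upper bound in the third:
\begin{align*}
\sum_{\psi\in E}\sup_{p\in\mathcal P}P_p(\psi)
&\leq e^{Cr}\sum_{\nu}\Big(\sum_{\psi\in E}\kappa(\psi)a_\nu(\psi)\Big)\sup_{p\in\mathcal P}b_\nu(np)\\
&=e^{Cr}\sum_\nu\sup_{p\in\mathcal P}\sum_{\psi\in E}\kappa(\psi)a_\nu(\psi)b_\nu(np)\\
&\leq e^{Cr}\sum_\nu\sup_{p\in\mathcal P}P_p\big(E,\ W=K(\nu)\big).
\end{align*}
We now apply Lemmas~\ref{lem:deviant} and~\ref{lem:count}, and absorb polynomial factors into $e^{Cr}$. This gives
\begin{equation}
\sum_{\psi\in E}\sup_{p\in\mathcal P}P_p(\psi)\leq e^{Cr}\max_{K\geq0}\ T_K\min\big(\delta,e^{-K/2}\big).
\label{eq:general}
\end{equation}
For $d=1$, put $K_0=2\log(1/\delta)$ and $y=\max(0,K-K_0)$. Then
\[
T_K\min\big(\delta,e^{-K/2}\big)\leq\delta\exp\big(3\sqrt{K_0}+3\sqrt y-y/2\big)\leq\delta\exp\big(3\sqrt{K_0}+9/2\big).
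\]
Together with \eqref{eq:general}, this proves the theorem.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:plug}}

\begin{proof}
We follow the competitive argument of \cite{ADOS}, with Theorem~\ref{thm:max} in place of the count of profiles. Fix $p\in\mathcal P$, and define
\[
E=\{\psi:\ell(T(\psi),\theta(p))\leq\varepsilon\},\qquad
\mathcal P'=\{p'\in\mathcal P:\ell(\theta(p'),\theta(p))>2\varepsilon\}.
\]
By assumption $P_p(E)\geq1-\delta$. By the triangle inequality, $P_{p'}(E)\leq\delta$ for every $p'\in\mathcal P'$. If some $\beta$-approximate PML distribution for $\psi$ belongs to $\mathcal P'$, then
\[
P_p(\psi)\leq\beta^{-1}\sup_{p'\in\mathcal P'}P_{p'}(\psi).
\]
By Theorem~\ref{thm:max} applied to $\mathcal P'$, the patterns of $E$ with this property have total probability at most $\Phi_n(\delta)/\beta$ under $P_p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:several}}

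\begin{proof}
Theorem~\ref{thm:elbo} and Corollary~\ref{cor:alg} were proved above for every $d$, and so was \eqref{eq:general}. Put $\eta=2(d+1)\log(n+1)/M_0$, which is at most $\eta_n$ and, for large $n$, less than $1$. By Lemma~\ref{lem:count},
\[
T_K\min\big(\delta,e^{-K/2}\big)\leq e^{\eta K/2}\,\delta^{1-\eta}e^{-\eta K/2}=\delta^{1-\eta}.
\]
This gives the maximal inequality. The proof of Corollary~\ref{cor:plug} is unchanged, and the case $\delta=1$ gives $\hat R_n\leq Cr$.

For the lower bound we evaluate each profile at its empirical distribution, as in \cite{OSZ}. Take $h$ and $J$ from the proof of Theorem~\ref{thm:elbo}, and let $I_t$ be the set of integers in $[h^2t^2,h^2(t+1)^2)$. For $t\geq1$,
\[
\sum_{l\in I_t}q_l(l)\geq\frac{h^2(2t+1)}{e\,h(t+1)}\geq2.
\]
Choose one multiplicity vector in each of the $J^d$ boxes $I_{t_1}\times\dots\times I_{t_d}$, with $t\in\{1,\dots,J\}^d$. Give the remaining observations to one last symbol. Its coordinates are at least $n/2$, so it lies in no box, and distinct choices give distinct profiles.

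Under the distribution defined by $np_j=m_j$, such a profile has probability at least $\gamma(n)^d\prod_jq_{m_j}(m_j)$. The factor of the last symbol is at least $\gamma(n)^{-d}$. Summing over all choices,
\[
\sum_{\psi}P^*_\infty(\psi)\geq\prod_{t\in\{1,\dots,J\}^d}\ \prod_{a=1}^d\ \sum_{l\in I_{t_a}}q_l(l)\geq2^{dJ^d}.
\]
By \eqref{eq:shtarkov}, $\hat R_n\geq cr$.
\end{proof}

\end{document}
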